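\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\kk}{K\"ahler\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Alexandrov-Fenchel inequalities in every degree]{Mixed Lefschetz Operators and Alexandrov-Fenchel Inequalities in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge-Riemann bilinear relations in bidegree $(1,1)$ imply the Alexandrov-Fenchel and Khovanskii-Teissier inequalities. We show that an inequality of the same form holds in every bidegree. If $D(\omega_1,\dots,\omega_m)$ is the absolute value of the determinant of a product of \kk classes acting on $H^{p,q}$, then
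$D(\omega_1,\omega_2,\dots)^2\geq D(\omega_1,\omega_1,\dots)\,D(\omega_2,\omega_2,\dots)$.
We prove a stronger statement about individual eigenvalues and determine the cases of equality. We also show that $D$ increases with each argument. A consequence is a sharp quantitative form of the mixed Hard Lefschetz Theorem. The results hold for all polarized Hodge-Lefschetz modules, and therefore for polytopes, matroids and degenerations of Hodge structure. The proofs use only the unmixed theorems, and they yield the mixed ones without appeal to variations of Hodge structure.
\end{abstract}

\footnotetext[1]{AMS Subject Classification: Primary 32Q15, Secondary 14C30, 32G20, 52A39, 52B20. Keywords: Mixed Hard Lefschetz Theorem, Hodge-Riemann bilinear relations, Alexandrov-Fenchel inequality, Khovanskii-Teissier inequality.}

\maketitle

\section{Introduction}

Let $X$ be a compact, connected \kk manifold of dimension $k$. Given $p,q\geq0$ with $m:=k-p-q\geq 0$ and real $(1,1)$-classes $\omega_1,\dots,\omega_m$, cup product defines a map
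\begin{equation}\label{lefmap}
L(\omega_1,\dots,\omega_m)\colon H^{p,q}(X)\to H^{p+m,q+m}(X)
\end{equation}
between spaces of equal dimension. The Hard Lefschetz Theorem (HLT) and the Hodge-Riemann bilinear relations (HRR) describe this map when all the $\omega_j$ are equal to one \kk class. Following work of Gromov \cite{gromov} and Timorin \cite{timorin1}, they were extended to distinct classes by Dinh and Nguy\^en \cite{dn} and by Cattani \cite{cattani}:

\begin{theorem}[{\bf Mixed HLT and HRR}]\label{mixed}
If $\omega_0,\dots,\omega_m$ are \kk classes, then (\ref{lefmap}) is an isomorphism, and
$$i^{p-q}(-1)^{\frac{(p+q)(p+q-1)}2}\int_X\alpha\,\bar\alpha\,\omega_1\cdots\omega_m\ >\ 0$$
for every non-zero $\alpha\in H^{p,q}(X)$ with $\omega_0\omega_1\cdots\omega_m\,\alpha=0$.
\end{theorem}

For $p=q=0$ the map (\ref{lefmap}) is the intersection number $(\omega_1\cdots\omega_k)$, and much more is known about it than that it is non-zero. It increases with each argument, and it satisfies the analog of the Alexandrov-Fenchel inequality (AF) for mixed volumes \cite{khov,teissier,gromov}:

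\begin{theorem}[{\bf Khovanskii-Teissier}]\label{kt}
If $\omega_1,\dots,\omega_k$ are \kk classes, then
$$(\omega_1\,\omega_2\,\omega_3\cdots\omega_k)^2\ \geq\ (\omega_1\,\omega_1\,\omega_3\cdots\omega_k)\,(\omega_2\,\omega_2\,\omega_3\cdots\omega_k).$$
\end{theorem}

This inequality, which accounts for many of the applications of Hodge theory to convexity and combinatorics, uses HRR only in bidegree $(1,1)$. One would like to know what corresponds to it in the other bidegrees. The difficulty is that the intersection form on $H^{p,q}$ in general has many eigenvalues of each sign, so that neither the Cauchy-Schwarz inequality nor its reverse is available. Indeed, Li \cite{li} obtains such inequalities for classes in $H^{p,p}$ only when certain Hodge numbers coincide. Fedotov's conjecture, which proposed higher-order versions of Shephard's determinantal inequalities, was disproved by van Handel \cite{vanhandel} by means of the higher HRR. Other inequalities have been drawn from HRR by Kotrbat\'y and Wannerer \cite{kw} for valuations and by Zeng \cite{zeng} for intersection numbers, and algebras with two generators are studied through total positivity in \cite{mms,mcdaniel}. In the unmixed case, a suitable product of the determinants of the Lefschetz maps is log-concave; this is closely tied to the convexity of polarizing cones (see \cite[Proposition~1.2.2]{kk} and \cite[\S2.1]{completions}). As far as we know, none of these works extends Theorem~\ref{kt} to the maps (\ref{lefmap}).

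In this paper we give such an extension, with no restriction on $X$ or on $(p,q)$. Fix bases of the source and target of (\ref{lefmap}) and set
$$D(\omega_1,\dots,\omega_m)\ :=\ |\det L(\omega_1,\dots,\omega_m)|.$$
A change of bases multiplies $D$ by a constant and affects none of the statements below.

\begin{theorem}[{\bf AF in every bidegree}]\label{main1}
Let $m\geq2$, let $\omega_1,\dots,\omega_m$ be \kk classes, and write $L_{ij}=L(\omega_i,\omega_j,\omega_3,\dots,\omega_m)$. Then the endomorphism
$L_{11}^{-1}L_{12}L_{22}^{-1}L_{12}$
of $H^{p,q}(X)$ is diagonalizable, and its eigenvalues are real and at least $1$. In particular,
\begin{equation}\label{afintro}
D(\omega_1,\omega_2,\omega_3,\dots,\omega_m)^2\ \geq\ D(\omega_1,\omega_1,\omega_3,\dots,\omega_m)\,D(\omega_2,\omega_2,\omega_3,\dots,\omega_m).
\end{equation}
Equality holds if and only if $\omega_1\cdot H^{p,q}(X)=\omega_2\cdot H^{p,q}(X)$.
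\end{theorem}

For $p=q=0$ this is Theorem~\ref{kt}, together with the fact that equality forces $\omega_1$ and $\omega_2$ to be proportional.

\begin{theorem}[{\bf Quantitative mixed HLT}]\label{main2}
If $m\geq1$ and $\omega_1,\dots,\omega_m$ are \kk classes, then
$$D(\omega_1,\dots,\omega_m)^m\ \geq\ \prod_{j=1}^m D(\omega_j,\dots,\omega_j),$$
with equality if and only if all the subspaces $\omega_j\cdot H^{p,q}(X)$ coincide.
\end{theorem}

Thus a mixed Lefschetz map is, in determinant, never closer to degenerating than the geometric mean of the unmixed ones.

\begin{theorem}[{\bf Monotonicity}]\label{main3}
If $m\geq1$ and $\omega,\omega_1,\dots,\omega_m$ are \kk classes, then for $t\geq0$ the function $D(\omega_1+t\omega,\omega_2,\dots,\omega_m)$ is a polynomial in $t$ of degree $h^{p,q}(X)$, all of whose coefficients are positive. Hence $D$ does not decrease when nef classes are added to its arguments.
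\end{theorem}

For integral classes these determinants are topological invariants. We deduce, for instance, that the discriminant of the lattice of vanishing cycles of a complete intersection satisfies AF as a function of the ample divisors which cut it out (Corollary~\ref{lattice}). In dimension zero this discriminant is the number of points, and one recovers Theorem~\ref{kt}.

We prove the three theorems for the polarized Hodge-Lefschetz modules of \cite{cattani}, and so they apply in every setting where HLT and HRR are known. The mixed theorems are derived in \cite{cattani} from the Descent Lemma of \cite{cks}, which rests on the asymptotic theory of variations of Hodge structure; an algebraic treatment of descent has since been given by Amini, Huh and Larson \cite{ahl}. We need neither. Theorem~\ref{main2} serves as an a priori estimate, and a continuity argument establishes it together with Theorem~\ref{mixed}.

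In \S2 we recall polarized Hodge-Lefschetz modules and attach to them their Hermitian forms and determinants. The core of the paper is \S3, where we compare two Lefschetz operators. The main theorems are proved in \S4. In \S5 we work out some consequences and show by examples which other properties of mixed volumes do not carry over.

\section{Polarized Hodge-Lefschetz modules}

We use the notion introduced in \cite{cattani}, stated in terms of its bigrading.

\begin{definition}\label{module}
A {\em polarized Hodge-Lefschetz module} of weight $k$ consists of a finite-dimensional real vector space $V$, a non-degenerate bilinear form $S$ on $V$ of parity $(-1)^k$, a space $\ga$ of commuting real endomorphisms of $V$, and an element $N_0\in\ga$, subject to the following conditions.
\begin{enumerate}
\item $V_\C=\bigoplus_{0\leq p,q\leq k}V^{p,q}$ with $\overline{V^{p,q}}=V^{q,p}$, and $S(V^{p,q},V^{p',q'})=0$ unless $p+p'=q+q'=k$.
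\item Every $T\in\ga$ maps $V^{p,q}$ to $V^{p-1,q-1}$ and satisfies $S(Tu,v)=-S(u,Tv)$.
\item $N_0$ has the {\em Lefschetz property}: $N_0^m\colon V^{p,q}\to V^{p-m,q-m}$ is an isomorphism whenever $m=p+q-k\geq0$.
\item For such $p,q,m$ we have $i^{p-q}S(v,N_0^m\bar v)>0$ for all non-zero $v\in V^{p,q}\cap\ker N_0^{m+1}$.
\end{enumerate}
A {\em polarizing set} is a convex subset of $\ga$ which contains $N_0$ and all of whose elements have the Lefschetz property.
\end{definition}

The polarizing cone of \cite{cattani} is a polarizing set. We put $V^{p,q}=0$ for indices outside the range in (1), and we call $p+q-k$ the {\em level} of $V^{p,q}$.

\medskip
\noindent{\bf Example (Compact \kk manifolds.)} Take $V=H^*(X,\R)$, $V^{p,q}=H^{k-q,k-p}(X)$, and $S(\alpha,\beta)=(-1)^{d(d-1)/2}\int_X\alpha\beta$ for $\alpha$ of degree $d$. Let $\ga$ be the space of real $(1,1)$-classes, acting by cup product, and let $N_0$ be a \kk class. Conditions (3) and (4) are the classical HLT and HRR, and the \kk cone is a polarizing set.

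\medskip
\noindent{\bf Example (Lefschetz modules.)} Let $M=\bigoplus_{j=0}^kM^j$ be a Lefschetz module in the sense of \cite{ahl}, with pairing $Q$. Put $V^{k-j,k-j}=M^j_\C$ and $S(u,v)=(-1)^jQ(u,v)$ for $u\in M^j$. This covers the intersection cohomology of an arbitrary convex polytope \cite{karu}, the Chow ring of a matroid \cite{ahk}, and Soergel modules \cite{ew}. In each case the ample cone is a polarizing set.

\medskip
\noindent{\bf Example (Degenerations.)} The limit mixed Hodge structure of a polarized variation of Hodge structure with unipotent monodromy gives a polarized Hodge-Lefschetz module \cite[Theorem~3.1]{cattani}. The open cone spanned by the logarithms of the monodromies is a polarizing set.

\medskip

Suppose that $V^{p,q}$ has level $m\geq0$, and let $P=T_1\cdots T_m$ with $T_j\in\ga$; for $m=0$ we take $P=1$. For $u,v\in V^{p,q}$ set
\begin{equation}\label{form}
h_P(u,v)\ :=\ i^{p-q}S(u,P\bar v)\ =\ (-1)^m\,i^{p-q}S(Pu,\bar v).
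\end{equation}
Since $(-1)^{k+m}=i^{2(p-q)}$, the form $h_P$ is Hermitian. We fix a basis of each $V^{p,q}$ and define
$$\Delta^{p,q}(T_1,\dots,T_m)\ :=\ |\det h_{T_1\cdots T_m}|,$$
with the convention that $\Delta^{p,q}=1$ if $V^{p,q}=0$. The form $S$ pairs $V^{p-m,q-m}$ perfectly with $\overline{V^{p,q}}$. Hence $\Delta^{p,q}$ is, up to a positive constant, the absolute value of the determinant of $P\colon V^{p,q}\to V^{p-m,q-m}$. In the first example, the function $D$ of the Introduction is a constant multiple of $\Delta^{k-q,k-p}$.

\begin{lemma}\label{basic}
Let $V^{p,q}$ and $P$ be as above, let $T,T'\in\ga$, and put $K=V^{p,q}\cap\ker(TP)$.
\begin{enumerate}
\item $h_P(Tu,T'v)=-h_{TT'P}(u,v)$ for all $u,v\in V^{p+1,q+1}$.
\item $K$ is the $h_P$-orthogonal complement of $T\cdot V^{p+1,q+1}$ in $V^{p,q}$.
\item If $h_P$ is positive definite on $K$, then $V^{p,q}=K\oplus T\cdot V^{p+1,q+1}$.
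\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from (2) in Definition~\ref{module}. For $u\in V^{p,q}$ and $v\in V^{p+1,q+1}$ we have $h_P(u,Tv)=\pm\, i^{p-q}S(TPu,\bar v)$. The vector $TPu$ lies in $V^{k-q-1,k-p-1}$, which $S$ pairs perfectly with $\overline{V^{p+1,q+1}}$. This gives (2). By (2), a vector in $K\cap T\cdot V^{p+1,q+1}$ is isotropic, and the dimensions of these two subspaces add up to at least $\dim V^{p,q}$. This gives (3).
\end{proof}

\begin{definition}
A convex set $\Omega\subset\ga$ containing $N_0$ is {\em admissible} if $\Delta^{p,q}(T_1,\dots,T_m)\neq0$ for every $V^{p,q}$ of level $m\geq1$ and all $T_1,\dots,T_m\in\Omega$.
\end{definition}

In other words, $\Omega$ is admissible if the mixed HLT holds on it. We note that every element of an admissible set is injective on each $V^{p,q}$ of positive level. The next lemma is the usual deformation of signatures (cf.\ \cite{timorin1}).

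\begin{lemma}\label{hr}
Let $\Omega$ be admissible, let $V^{p,q}$ have level $m\geq0$, let $T_0,\dots,T_m\in\Omega$, and put $P=T_1\cdots T_m$. Then $h_P$ is positive definite on $V^{p,q}\cap\ker(T_0P)$.
\end{lemma}

\begin{proof}
The form $h_P$ is non-degenerate. By Lemma~\ref{basic}(1), its restriction to $T_0\cdot V^{p+1,q+1}$ is isometric to $-h_{T_0^2P}$, which is non-degenerate as well. The signatures of these two forms are therefore constant on the connected set $\Omega^{m+1}$. By Lemma~\ref{basic}(2), so is the signature of $h_P$ on $V^{p,q}\cap\ker(T_0P)$. At $T_0=\dots=T_m=N_0$ this last form is positive definite.
\end{proof}

\section{Pairs of Lefschetz operators}

Throughout this section $\Omega$ is an admissible set and $V^{p,q}$ has level $m\geq 1$. We write $\Delta$ for $\Delta^{p,q}$.

\begin{prop}\label{cross}
Suppose that $m\geq2$. Let $a,b,T_3,\dots,T_m\in\Omega$ and $R=T_3\cdots T_m$. For $x,y\in\{a,b\}$ let $L_{xy}\colon V^{p,q}\to V^{p-m,q-m}$ be the isomorphism given by $xyR$. Then
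$$E\ :=\ L_{aa}^{-1}L_{ab}L_{bb}^{-1}L_{ab}$$
is diagonalizable, its eigenvalues are real and at least $1$, and
\begin{equation}\label{rank}
{\rm rank}(E-1)\ =\ \dim\,(a\cdot V^{p,q}+b\cdot V^{p,q})-\dim V^{p,q}.
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma~\ref{hr} twice, at two consecutive levels. The space $V^{p-1,q-1}$ has level $m-2\geq0$. By Lemmas~\ref{basic} and \ref{hr} it has an $h_R$-orthogonal decomposition
$$V^{p-1,q-1}\ =\ b\cdot V^{p,q}\oplus K',\qquad K'=V^{p-1,q-1}\cap\ker(bR),$$
and $h_R$ is positive definite on $K'$. Since $b$ is injective on $V^{p,q}$, there are unique linear maps $\phi\colon V^{p,q}\to V^{p,q}$ and $\pi\colon V^{p,q}\to K'$ such that
\begin{equation}\label{split}
a\,u\ =\ b\,\phi(u)+\pi(u).
\end{equation}
Applying $bR$ to (\ref{split}) gives $\phi=L_{bb}^{-1}L_{ab}$, and hence $L_{aa}E=L_{ab}\,\phi$. It then follows from the two expressions in (\ref{form}) that
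$$h_{b^2R}(\phi u,\phi v)\ =\ h_{abR}(\phi u,v)\ =\ h_{a^2R}(Eu,v).$$
On the other hand, (\ref{split}) and Lemma~\ref{basic}(1) give
$$h_{a^2R}(u,v)\ =\ -h_R(au,av)\ =\ h_{b^2R}(\phi u,\phi v)-h_R(\pi u,\pi v).$$
Combining the two equalities, we obtain
\begin{equation}\label{key}
h_{a^2R}\bigl((E-1)u,v\bigr)\ =\ h_R(\pi u,\pi v)\ ;\qquad u,v\in V^{p,q}.
\end{equation}

The right side of (\ref{key}) is positive semidefinite, but $h_{a^2R}$ is in general indefinite. This is where the commutativity of $a$ and $b$ is decisive. For $w\in V^{p+1,q+1}$ we have $a(bw)=b(aw)$, and therefore
$$\pi\bigl(b\cdot V^{p+1,q+1}\bigr)\ =\ 0.$$
Lemmas~\ref{basic} and \ref{hr}, now with $T_0=b$ and $P=a^2R$, give an $h_{a^2R}$-orthogonal decomposition
$$V^{p,q}\ =\ b\cdot V^{p+1,q+1}\oplus K,\qquad K=V^{p,q}\cap\ker(a^2bR),$$
with $h_{a^2R}$ positive definite on $K$. By (\ref{key}) and the non-degeneracy of $h_{a^2R}$, the operator $E-1$ vanishes on the first summand and takes its values in $K$. On $K$ it is self-adjoint and positive semidefinite for the inner product $h_{a^2R}$. This proves the assertions about the eigenvalues.

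Finally, (\ref{key}) shows that $E-1$ and $\pi$ have the same rank. The image of $\pi$ is isomorphic to $(a\cdot V^{p,q}+b\cdot V^{p,q})/b\cdot V^{p,q}$, and (\ref{rank}) follows.
\end{proof}

\begin{corollary}\label{af}
In the notation of Proposition~\ref{cross},
$$\Delta(a,b,T_3,\dots,T_m)^2\ \geq\ \Delta(a,a,T_3,\dots,T_m)\,\Delta(b,b,T_3,\dots,T_m),$$
with equality if and only if $a\cdot V^{p,q}=b\cdot V^{p,q}$.
\end{corollary}

\begin{proof}
The ratio of the two sides is $|\det E|$. By Proposition~\ref{cross} it is at least $1$, and it equals $1$ only when $E=1$. The subspaces $a\cdot V^{p,q}$ and $b\cdot V^{p,q}$ have the dimension of $V^{p,q}$, so by (\ref{rank}) this happens exactly when they coincide.
\end{proof}

The passage from two operators to $m$ operators is the same as for mixed volumes.

\begin{corollary}\label{product}
For $T_1,\dots,T_m\in\Omega$,
$$\Delta(T_1,\dots,T_m)^m\ \geq\ \prod_{j=1}^m\Delta(T_j,\dots,T_j),$$
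with equality if and only if all the subspaces $T_j\cdot V^{p,q}$ coincide.
\end{corollary}

\begin{proof}
For $\alpha\in\Z_{\geq0}^m$ with $\sum\alpha_j=m$, let $\Delta_\alpha$ be the value of $\Delta$ on the list in which $T_j$ appears $\alpha_j$ times. Set
$$\psi(\alpha)\ =\ \log\Delta_\alpha-\frac1m\sum_j\alpha_j\log\Delta_{me_j}.$$
Then $\psi(me_j)=0$. If $i\neq j$ and $\alpha_i,\alpha_j\geq1$, Corollary~\ref{af} gives
\begin{equation}\label{concave}
2\psi(\alpha)\ \geq\ \psi(\alpha+e_i-e_j)+\psi(\alpha-e_i+e_j),
\end{equation}
with equality if and only if $T_i\cdot V^{p,q}=T_j\cdot V^{p,q}$.

Among the points where $\psi$ is minimal, choose one for which $\sum\alpha_j^2$ is largest. Suppose it has two non-zero coordinates. Then both points on the right of (\ref{concave}) are minima, and one of them has a larger sum of squares, a contradiction. So the minimum is attained at some $me_j$, and $\psi\geq0$. For $\alpha=(1,\dots,1)$ this is the desired inequality.

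If $\psi(1,\dots,1)=0$, then (\ref{concave}) is an equality at $\alpha=(1,\dots,1)$ for all $i\neq j$, and the subspaces coincide. Conversely, if they coincide, (\ref{concave}) is always an equality. The preceding argument then applies to $-\psi$ as well, and $\psi=0$.
\end{proof}

We turn to the dependence of $\Delta$ on a single argument. Two indefinite Hermitian forms cannot in general be diagonalized together. We show instead that two Lefschetz forms can be made block tridiagonal, in a way that recalls the tridiagonal matrices of the Routh-Hurwitz theory.

\begin{prop}\label{positive}
Let $a,b,T_2,\dots,T_m\in\Omega$ and $n=\dim V^{p,q}$. There are positive numbers $\gamma_0,\dots,\gamma_n$ such that
$$\Delta(sa+tb,T_2,\dots,T_m)\ =\ \sum_{j=0}^n\gamma_j\,s^{n-j}t^j\qquad\text{for all }s,t\geq0.$$
\end{prop}

\begin{proof}
Put $R=T_2\cdots T_m$ and $B_j=V^{p+j,q+j}$ for $j\geq0$. Let $c_0,c_1,c_2,\dots$ be the alternating sequence $b,a,b,\dots$, and define
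$$\sigma_j=c_0c_1\cdots c_{j-1},\qquad R_j=\sigma_j^2R,\qquad K_j=B_j\cap\ker(abR_j),$$
where $\sigma_0=1$. The space $B_j$ has level $m+2j$, which is the number of factors in $aR_j$ and in $bR_j$. Lemmas~\ref{basic} and \ref{hr} give the following:
\begin{enumerate}
\item[(i)] both $h_{aR_j}$ and $h_{bR_j}$ are positive definite on $K_j$;
\item[(ii)] $K_j$ is $h_{aR_j}$-orthogonal to $b\cdot B_{j+1}$ and $h_{bR_j}$-orthogonal to $a\cdot B_{j+1}$;
\item[(iii)] $B_j=K_j\oplus c_j\cdot B_{j+1}$.
\end{enumerate}
Each $c_j$ is injective on $B_{j+1}$. By (iii), therefore,
$$V^{p,q}\ =\ \bigoplus_{j\geq0}\sigma_j\cdot K_j,\qquad \sigma_j\cdot K_j\cong K_j.$$

Let $x=sa+tb$ with $s,t$ real. For $i\leq j$, $u\in K_i$ and $v\in K_j$, Lemma~\ref{basic}(1) gives
\begin{equation}\label{entries}
h_{xR}(\sigma_iu,\sigma_jv)\ =\ (-1)^i\,\bigl(s\,h_{aR_i}+t\,h_{bR_i}\bigr)(u,\,c_i\cdots c_{j-1}v).
\end{equation}
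If $j\geq i+2$, the vector $c_i\cdots c_{j-1}v$ lies in both $a\cdot B_{i+1}$ and $b\cdot B_{i+1}$, and (\ref{entries}) vanishes by (ii). If $j=i+1$, then (ii) removes one of the two terms. What remains is $t$ times a constant when $i$ is even, and $s$ times a constant when $i$ is odd. As for $j=i$, by (i) we may choose a basis of $K_i$ that is orthonormal for $h_{aR_i}$ and orthogonal for $h_{bR_i}$.

Write the matrix of $h_{xR}$ in the resulting basis of $V^{p,q}$, and multiply its $i$-th block row by $(-1)^i$. We obtain a matrix $\Lambda+J$ with the following properties. The matrix $\Lambda$ is diagonal, with entries $s+\lambda_\nu t$, $\lambda_\nu>0$, $1\leq\nu\leq n$. The matrix $J$ is skew-Hermitian, and its only non-zero blocks are in the positions $(i,i+1)$ and $(i+1,i)$. These blocks are constant matrices multiplied by $t$ for even $i$, and by $s$ for odd $i$. Expanding in the principal minors of $J$,
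\begin{equation}\label{expand}
\det(\Lambda+J)\ =\ \sum_{I\subset\{1,\dots,n\}}\det(J_I)\prod_{\nu\notin I}(s+\lambda_\nu t).
\end{equation}

Fix $I$, and list first those of its elements that belong to blocks of even index. Then
$$J_I\ =\ \begin{pmatrix}0&N\\-N^*&0\end{pmatrix},$$
so $\det J_I=|\det N|^2$ if $N$ is square, and $\det J_I=0$ otherwise. A non-zero term in the expansion of $\det N$ corresponds to a partition of $I$ into pairs whose members lie in consecutive blocks. Let $e_i$ be the number of pairs joining blocks $i$ and $i+1$, and put $e_{-1}=0$. Then $e_{i-1}+e_i$ is the number of elements of $I$ in block $i$, so the $e_i$ are determined by $I$. Consequently $\det N$ is a constant multiple of the single monomial $t^{e_0+e_2+\cdots}s^{e_1+e_3+\cdots}$, and $\det J_I$ is a monomial with non-negative coefficient.

Thus every term of (\ref{expand}) is a form of degree $n$ with non-negative coefficients, and the term $I=\emptyset$ has all its coefficients positive. Since $\Delta(x,T_2,\dots,T_m)$ is a positive constant times $|\det(\Lambda+J)|$, the proposition follows.
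\end{proof}

\section{Mixed Lefschetz theorems and Alexandrov-Fenchel inequalities}

So far we have assumed the mixed HLT. But Corollary~\ref{product} bounds the mixed determinants from below in terms of the unmixed ones alone, and this allows us to remove the assumption.

\begin{theorem}\label{admissible}
Every polarizing set $\CC$ of a polarized Hodge-Lefschetz module is admissible. Hence the mixed HLT and HRR hold on $\CC$.
\end{theorem}

\begin{proof}
It is enough to show that the convex hull $\Omega$ of $N_0$ and finitely many elements of $\CC$ is admissible. The set $\Omega$ is compact and its elements have the Lefschetz property. So there is an $\epsilon>0$ such that
$$\Delta^{p,q}(T,\dots,T)\ \geq\ \epsilon$$
for all $T\in\Omega$ and all $V^{p,q}$ of positive level.

For $0\leq\tau\leq1$ put $\Omega_\tau=(1-\tau)N_0+\tau\Omega$, a convex subset of $\Omega$ that contains $N_0$. Let $\mu(\tau)$ be the minimum of $\Delta^{p,q}(T_1,\dots,T_m)$ over all $V^{p,q}$ of positive level $m$ and all $T_1,\dots,T_m\in\Omega_\tau$. By compactness $\mu$ is continuous, and $\mu(0)\geq\epsilon$. If $\mu(\tau)>0$, then $\Omega_\tau$ is admissible, and Corollary~\ref{product} gives $\mu(\tau)\geq\epsilon$. Thus $\mu$ takes no value in the interval $(0,\epsilon)$. It follows that $\mu(1)\geq\epsilon$, so $\Omega$ is admissible. The mixed HRR now follow from Lemma~\ref{hr}.
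\end{proof}

We can now state our results for an arbitrary module.

\begin{theorem}\label{general}
Let $\CC$ be a polarizing set of a polarized Hodge-Lefschetz module, let $V^{p,q}$ have level $m\geq1$, and write $\Delta=\Delta^{p,q}$. Let $a,b,T_1,\dots,T_m\in\CC$.
\begin{enumerate}
\item If $m\geq2$, the operator $E$ of Proposition~\ref{cross} is diagonalizable with real eigenvalues $\geq1$, and
$$\Delta(a,b,T_3,\dots,T_m)^2\ \geq\ \Delta(a,a,T_3,\dots,T_m)\,\Delta(b,b,T_3,\dots,T_m).$$
Equality holds if and only if $a\cdot V^{p,q}=b\cdot V^{p,q}$.
\item $\Delta(T_1,\dots,T_m)^m\geq\prod_j\Delta(T_j,\dots,T_j)$, with equality if and only if the subspaces $T_j\cdot V^{p,q}$ coincide.
\item For $s,t\geq0$, $\Delta(sa+tb,T_2,\dots,T_m)$ is a form of degree $\dim V^{p,q}$ in $s,t$, all of whose coefficients are positive.
\item If $\CC$ is an open cone and $U_1,\dots,U_m$ lie in its closure, then
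$$\Delta(T_1+U_1,\dots,T_m+U_m)\ \geq\ \Delta(T_1,\dots,T_m).$$
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{admissible} we may take $\Omega=\CC$ in \S3. Then (1) is Proposition~\ref{cross} with Corollary~\ref{af}, (2) is Corollary~\ref{product}, and (3) is Proposition~\ref{positive}. If all the $U_j$ lie in $\CC$, then (4) follows by applying (3) to one argument at a time. The general case follows by continuity.
\end{proof}

For the cohomology of a compact \kk manifold, Theorem~\ref{admissible} becomes Theorem~\ref{mixed}, and Theorem~\ref{general} becomes Theorems~\ref{main1}, \ref{main2} and \ref{main3}.

\begin{rem}
The inequalities in Theorem~\ref{general} extend by continuity to the closure of $\CC$, and in particular to nef classes. Part (1) also implies that, for $a,b\in\CC$, the sequence obtained by evaluating $\Delta$ on $m-j$ copies of $a$ and $j$ copies of $b$, $0\leq j\leq m$, is log-concave.
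\end{rem}

\section{Consequences and examples}

We begin with integral classes. Let $X$ be a smooth, connected projective variety of dimension $k$, and let $H^j_\Z(X)$ denote $H^j(X,\Z)$ modulo torsion. For ample line bundles $A_1,\dots,A_m$, $1\leq m\leq k$, consider the index
$$\delta(A_1,\dots,A_m)\ :=\ \bigl[\,H_\Z^{k+m}(X):c_1(A_1)\cdots c_1(A_m)\cdot H_\Z^{k-m}(X)\,\bigr].$$
It measures the failure of the mixed HLT over the integers. Suppose that $Y_j\in|A_j|$ and that each $Y_1\cap\dots\cap Y_j$ is smooth of codimension $j$. The {\em vanishing lattice} of $Y=Y_1\cap\dots\cap Y_m$ is the orthogonal complement of $H_\Z^{k-m}(X)$ in $H_\Z^{k-m}(Y)$.

\begin{corollary}\label{lattice}
The integer $\delta$ does not decrease when its arguments are tensored with nef line bundles, and for $m\geq 2$,
$$\delta(A_1,A_2,A_3,\dots,A_m)^2\ \geq\ \delta(A_1,A_1,A_3,\dots,A_m)\,\delta(A_2,A_2,A_3,\dots,A_m).$$
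For $Y$ as above, $\delta(A_1,\dots,A_m)$ is the absolute value of the discriminant of the vanishing lattice.
\end{corollary}

\begin{proof}
The index $\delta$ is the absolute value of the determinant of the Lefschetz map in integral bases. Up to a constant independent of the $A_j$, it is the product of the functions $D$ over all $(p,q)$ with $p+q=k-m$. So the first two assertions follow from Theorems~\ref{main3} and \ref{main1}.

Put $d=k-m$. By the Lefschetz hyperplane theorem, $H_j(X,Y;\Z)=0$ for $j\leq d$. Hence $H^{d}(X,Y;\Z)=0$ and $H^{d+1}(X,Y;\Z)$ is torsion free. It follows that $H^d_\Z(X)$ is a primitive sublattice of the unimodular lattice $H^d_\Z(Y)$. By Poincar\'e duality on $X$ its discriminant is $\pm\delta$. A non-degenerate primitive sublattice of a unimodular lattice and its orthogonal complement have the same discriminant up to sign.
\end{proof}

When the unmixed determinants can be computed, Theorem~\ref{main2} becomes an explicit inequality. For a Hermitian $k\times k$ matrix $A$ put $\omega_A=i\sum A_{\mu\nu}\,dz_\mu\wedge d\bar z_\nu$. We give the space $\Lambda^{p,q}$ of constant $(p,q)$-forms on $\C^k$ the basis $dz_I\wedge d\bar z_J$, and we write $n_{p,q}=\binom kp\binom kq$ for its dimension, which is zero if $p$ or $q$ is negative. The following is a sharp form of Timorin's theorem \cite{timorin1}.

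\begin{corollary}\label{linear}
Let $A_1,\dots,A_m$ be positive definite, $m=k-p-q\geq1$. The absolute value of the determinant of $\omega_{A_1}\wedge\dots\wedge\omega_{A_m}\colon\Lambda^{p,q}\to\Lambda^{p+m,q+m}$ is at least
$$\prod_{j\geq0}\Bigl(\frac{(m+j)!}{j!}\Bigr)^{n_{p-j,q-j}-n_{p-j-1,q-j-1}}\ \prod_{l=1}^m(\det A_l)^{n_{p,q}/k}.$$
Equality holds when the $A_l$ are proportional.
\end{corollary}

\begin{proof}
By Theorem~\ref{main2} for a complex torus, it suffices to verify equality when all the $A_l$ are equal to one matrix $A$. Suppose first that $A$ is the identity, and declare the chosen bases orthonormal. If $u\in\Lambda^{p-j,q-j}$ is primitive, the $\mathfrak{sl}_2$ relations give
$$\|\omega_A^r\wedge u\|^2\ =\ \frac{r!\,(m+2j)!}{(m+2j-r)!}\,\|u\|^2,\qquad 0\leq r\leq m+2j.$$
So on the $j$-th summand of the Lefschetz decomposition, $\omega_A^m$ is $(m+j)!/j!$ times an isometry, and this accounts for the first product.

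In general $\omega_A$ is the pull-back of the standard form by some $g\in GL_k(\C)$ with $|\det g|^2=\det A$. The determinant of $g^*$ on $\Lambda^{p,q}$ has absolute value $|\det g|^{(p+q)n_{p,q}/k}$, and on $\Lambda^{p+m,q+m}$ it has absolute value $|\det g|^{(p+q+2m)n_{p,q}/k}$. The ratio is $(\det A)^{m\,n_{p,q}/k}$, as required.
\end{proof}

\noindent{\bf Example (Simple polytopes.)} Fix the normal fan of a simple $k$-dimensional polytope, $k\geq4$, rational or not. Let $Q_1,\dots,Q_n$ be a basis of the space of virtual polytopes on this fan, modulo translations. For polytopes $P_1,\dots,P_{k-2}$ with this normal fan, form the matrix of mixed volumes
$$\bigl(\,{\rm Vol}(Q_i,Q_j,P_1,\dots,P_{k-2})\,\bigr)_{i,j}\,.$$
The classical AF inequality amounts to the fact that this matrix has one positive eigenvalue. Theorem~\ref{general}, applied to the module of \cite{timorin2}, says that the absolute value of its determinant again satisfies AF, and is monotone, as a function of $P_1,\dots,P_{k-2}$.

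\medskip

The last two remarks indicate the limits of these results.

\begin{rem}\label{independent}
The inequality (\ref{afintro}) is not a formal consequence of Theorem~\ref{kt}. Let $k=4$ and $h^{1,1}=2$, let $a,b$ be non-proportional \kk classes, and put $s_j=(a^{4-j}b^j)$. Theorem~\ref{kt} says that $s_0,\dots,s_4$ is log-concave. In the basis $a,b$, the inequality (\ref{afintro}) for $p=q=1$ reads
$$(s_2^2-s_1s_3)^2\ \geq\ (s_1^2-s_0s_2)\,(s_3^2-s_2s_4).$$
(This special case is close to the total positivity results of \cite{mms,mcdaniel}.) For $0<\epsilon<1/6$ the sequence $1,\,1,\,1-\epsilon,\,1-3\epsilon,\,1-6\epsilon$ is positive and log-concave. But the two sides above are then $\epsilon^2(1+\epsilon)^2$ and $\epsilon^2(1+3\epsilon)$, and the inequality fails.

By a theorem of Shephard \cite{shephard}, this sequence consists of the mixed volumes of two convex bodies. These may be approximated by simple polytopes with a common normal fan. So the example also shows that the determinant must be taken on all of $V^{p,q}$ and cannot be restricted to a subspace.
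\end{rem}

\begin{rem}\label{nobm}
The Brunn-Minkowski inequality does not extend to $D$. On the variety of complete flags in $\C^3$, with fundamental classes $\varpi_1,\varpi_2$ and $p=q=1$, one finds
$$D(s\varpi_1+t\varpi_2)\ =\ s^2+st+t^2.$$
This polynomial is not log-concave on the \kk cone, and it has no real linear factor. Hence the positivity in Theorem~\ref{main3} cannot be strengthened to real-rootedness, and the concavity results quoted in the Introduction do not hold for an individual determinant. We do not know whether Theorem~\ref{general}(3) remains true, with non-negative coefficients, when $sa+tb$ is replaced by a combination of three or more elements of $\CC$.
\end{rem}

\end{document}
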